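# Every closed manifold of dimension at least three carries an exponentially mixing smooth flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed connected manifold of dimension at least three, with any smooth volume, we construct a $C^\infty$ volume-preserving flow with exponential decay of correlations. This settles the Dolgopyat–Pesin realization conjecture for exponential mixing. It also gives smooth time-independent incompressible exponential mixers on all tori and spheres of dimension at least three.

## 1. Introduction

Dolgopyat and Pesin asked which manifolds carry volume-preserving systems with exponential decay of correlations. The conjecture, as recorded in [O], is that every closed manifold of dimension at least three does.

**Previous results.**

- Every closed manifold of dimension at least two has a hyperbolic Bernoulli diffeomorphism [DP]. In dimension at least three it has a hyperbolic Bernoulli flow [HPT]. These results give no rate of mixing.
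- Exponential mixing holds for large classes of Anosov flows [D, L, TZ], which exist only on special manifolds.
- Ounesli [O] constructs exponentially mixing homeomorphisms on manifolds with certain singular foliations by surfaces.
- On tori there are time-dependent exponential mixers that are smooth and random [BCG, Me], or Lipschitz and time-periodic [ELM].
- Jiang and Zhang [JZ] recently constructed a smooth autonomous exponential mixer on $\mathbb T^3$, and hence on $\mathbb T^{3k}$. They leave the other tori for future work.

We prove the full conjecture, in the $C^\infty$ category and for flows.

**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension $d\ge3$, orientable or not, and let $\mu$ be a smooth positive probability density on $M$. There is a $C^\infty$ vector field $X$ with finitely many zeros whose flow $\Phi_t$ preserves $\mu$ and has the following property. For every $\alpha>0$ there are $C,\gamma>0$ such that*
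$$\Big|\int f\cdot g\circ\Phi_t\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Ce^{-\gamma |t|}\|f\|_{H^\alpha}\|g\|_{H^\alpha}.$$

This covers Hölder observables, and $\Phi_1$ is an exponentially mixing diffeomorphism isotopic to the identity. The condition $d\ge3$ is sharp for flows: exponential mixing forces positive entropy [DKR], and surface flows have zero entropy [Y].

**Corollary B.** *Let $M$ also be Riemannian, and let $\mu\propto e^{-U}\mathrm{vol}$ with $U$ smooth. For $0<\nu\le\frac12$, every solution of*
$$\partial_th+Xh=\nu(\Delta h-\nabla U\cdot\nabla h),\qquad \textstyle\int h\,d\mu=0,$$
*satisfies $\|h(t)\|_{L^2(\mu)}\le Ce^{-ct/|\log\nu|^2}\|h(0)\|_{L^2(\mu)}$, with $C,c>0$ independent of $\nu$.*

The constants are not explicit and depend on $M$ and $\mu$.

**Method and credit.** Our construction has a parallel in the work of Gao, He and Tadmor [GHT], who obtain the sampling rate $\nu^{1/2}$ using alternating shears, or a static drift on an extended phase space. They keep one model flow for all targets, and correct its incompatibility with the target by a scalar weight accumulated along trajectories.

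Here the manifold itself is the target. Almost all our orbits follow those of one fixed model, the suspension of a toral automorphism. The topology of $M$ enters only through a scalar, a delay in the return time (Sections 2 and 3). The delay is unbounded, and we control it with alternating trigonometric shears (Section 4). A random smooth time change then gives exponential mixing (Section 5). No estimate from [GHT] is used.

We borrow mirror-image plugs from Wilson [Wi], surgery by plugs from Kuperberg [K], volume-preserving blow-ups from Katok and Lewis [KL], and the strategy of combining surgery with cobordism generators from Gromov and Lawson [GL]. The Laplace-transform framework is that of Pollicott and Dolgopyat [D].

**Conventions.** Put $m=d-1$ and $I=[0,1]$. Densities are smooth and positive. The *flux* of $(X,\mu)$ on a transversal is the density $\mu(X,\cdot)$. A *time change* replaces $(X,\mu)$ by $(X/h,h\mu)$ with $h>0$ smooth. It preserves orbits, invariance and flux. Unnumbered constants may change from line to line.

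## 2. Plugs with arbitrary topology

Let $\Sigma$ be a compact $m$-manifold with boundary, with a density $\varphi$. A **plug** over $(\Sigma,\varphi)$ is a compact $d$-manifold $V$ with corners, carrying a density and a smooth divergence-free field $X$. A neighbourhood of $\partial V$ is identified with a neighbourhood of $\partial(\Sigma\times I)$, and there $X$ is a positive multiple of $\partial_t$ with flux $\varphi$. We require:

- **(P1)** For almost every $x$, the orbit of $(x,0)$ exits at $(x,1)$ after a finite time $\tau(x)$. These orbits fill almost all of $V$.
- **(P2)** $\varphi\{\tau>\ell\}\le Ce^{-c\ell}$.
- **(P3)** $X$ has finitely many zeros. The time these orbits spend in any given compact set without zeros is essentially bounded.

These properties survive time changes. So, after a time change near its boundary, a plug can be *inserted* in place of any flow box with the same base and flux.

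Inserting a plug into the interior of another plug gives a plug. Indeed, by (P3), almost every orbit crosses the box a uniformly bounded number of times. The map from $x$ to its $j$th entry point is injective and preserves flux. Properties (P1)–(P3) follow.

### 2.1. Finding flow boxes

We use the rank-one case of the Normal Deformation Theorem [RS, Theorem 4.7]. Let $Z$ be a closed submanifold of codimension at least two. Let $\xi,\xi'$ be homotopic line fields on a neighbourhood of $Z$, with $\xi$ nowhere tangent to $Z$. Then an isotopy moves $Z$ within that neighbourhood to some $Z'$, and carries $\xi|Z$ to $\xi'|Z'$.

**Lemma 2.1.** *Let $\Sigma\to Z$ be a Euclidean vector bundle of rank $k\ge1$ over a closed manifold, with $\dim\Sigma=m$, density $\varphi$, and disc bundles $\Sigma_\delta$. Embed $\Sigma_1\times[-1,1]$ in the interior of a plug. After an isotopy, and possibly reversing the last coordinate on some components, $\Sigma_\delta\times[-\delta,\delta]$ is a flow box with flux $\varphi$ for small $\delta$. No reversal is needed if $Z$ is finite.*

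*Proof.* Move $Z$ off the zeros of $X$. Since $\dim Z\le d-2$, the fields $\partial_t$ and $X$ are homotopic through nonvanishing fields near $Z$. The cited theorem makes them parallel along $Z$. If $Z$ is finite, rotations give them the same direction. Now $\Sigma_\delta\times\{0\}$ is transverse to $X$.

It remains to match the flux. For a density $h(y,z)\,dy\,dz$ on $\Sigma$, consider
$$(y,z)\mapsto(y,b(y,z)z),\qquad b^k=k\int_0^1t^{k-1}h(y,tz)\,dt.$$
Its Jacobian is $b^k+k^{-1}z\cdot\nabla_z b^k=h$. So any two densities are related near $Z$ by a diffeomorphism that fixes $Z$ and is isotopic to the identity. Apply this, and straighten the last coordinate along the flow. ∎

### 2.2. A saddle followed by its mirror image

Let $Y$ be a closed connected Riemannian manifold, possibly a point. Let $E=E_1\oplus\dots\oplus E_n$ be a sum of Euclidean bundles over $Y$ with metric connections, where $n\ge2$ and the total space has dimension $d$. Choose distinct nonzero reals $\lambda_i$ with $\sum\lambda_i\operatorname{rank}E_i=0$.

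Let $v$ be the gradient of a Morse function on $Y$, scaled so that $b=\operatorname{div}v/\operatorname{rank}E$ satisfies $|b|<\frac12\min|\lambda_i|$. The field
$$X=v^{\rm hor}+\sum_i(\lambda_i-b)\,z_i\cdot\partial_{z_i}$$
preserves $dy\,dz$, and $X\log|z_i|=\lambda_i-b$.

Write $z=z^++z^-$ according to the signs of the $\lambda_i$, and put $F=|z^+|^2-|z^-|^2$. Then $XF\ge c|z|^2$. The level $\Sigma=\{F=-1\}$ is a vector bundle over $Z=\{z^+=0,\ |z^-|=1\}$, with fibre coordinate $z^+$.

Remove from $\{|F|\le1\}$ all orbit segments that start on $\Sigma\setminus\Sigma_\delta$. What remains is a compact manifold with corners $W$, containing $Y$ in its interior. Glue $(W,X)$ to $(W,-X)$ along $\{F=1\}$, using flow coordinates as collars. The field and density are smooth on the resulting double $\widehat W$.

An orbit entering with $z^+\ne0$ retraces its path in the second copy and exits at the matching point. Its transit time satisfies
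$$\tau\le C+C\log^+(1/|z^+|).\tag{2.1}$$
This gives (P1) and (P2). The zeros are the critical points in the two copies of $Y$. Property (P3) follows from $XF\ge c|z|^2$ and the monotonicity of the Morse function. So $\widehat W$ is a plug over $\Sigma_\delta$.

**Surgery.** Let $Y$ be a point, $E^-=\mathbb R^{k+1}$ and $E^+=\mathbb R^{d-k-1}$, where $0\le k\le d-2$. Then $W$ is a collar of $\Sigma_\delta$ with a $(k+1)$-handle attached along $Z=S^k$. The two copies of the handle form $D^{k+1}\times S^{d-k-1}$. Thus inserting $\widehat W$ performs surgery on $Z$ with its product framing. By Lemma 2.1:

> **(S)** If $V$ carries a plug, so does the result of any interior surgery on a framed sphere of dimension at most $d-2$.

**Blow-up.** Let $\mathbb F=\mathbb R$ or $\mathbb C$. Suppose $E$ has fibre $\mathbb F^n$, with the coordinate lines as summands. Suppose its structure group consists of diagonal isometries, possibly composed with simultaneous complex conjugation, and use a connection with this group.

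Let $\widetilde E$ be the tautological line bundle over the projectivization $\mathrm P(E)$. Identify the complements of the zero sections of $E$ and $\widetilde E$ by
$$z=r\vartheta\ \longmapsto\ w=r^n\vartheta,\qquad|\vartheta|=1.$$
With $k=\dim_{\mathbb R}\mathbb F$, we have $r^{kn-1}dr=n^{-1}|w|^{k-1}d|w|$. So the density extends smoothly and positively to $\widetilde E$.

In a local trivialization, $\dot z=B(y)z$ with $B$ linear over $\mathbb F$. Hence
$$\dot w=Bw+(n-1)\operatorname{Re}\langle B\vartheta,\vartheta\rangle\,w.$$
The coefficient is a smooth function on $\mathrm P(E)$, so the field also extends smoothly.

Make this replacement in one half of $\widehat W$. Properties (P1) and (P2) are unchanged. The new zeros are the $n$ coordinate lines over each critical point. Since $\log(|z_i|/|z_j|)$ has constant nonzero derivative, the line $[z]$ spends bounded time outside any neighbourhood of the coordinate lines. So (P3) holds too.

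### 2.3. Cobordism

For a manifold $V$ with the boundary of $\Sigma\times I$, let $[V]$ be the cobordism class of $V\cup_\partial(\Sigma\times I)$. We take it in $\Omega_d$ in the oriented setting and in $\mathfrak N_d$ otherwise. Classes add under insertion.

We have $[\widehat W]=0$, because the corresponding closed manifold is $\partial(W\times I)$. The disc bundles of $E$ and $\widetilde E$ glue to form the fibrewise projective completion $\mathrm P(E\oplus\mathbb F)$. So the blown-up plug has class $\pm[\mathrm P(E\oplus\mathbb F)]$. Both signs are available, since the halves of $\widehat W$ have opposite orientations.

Call these manifolds $\mathrm P(E\oplus\mathbb F)$ *split*. They include all projectivized sums of at least three line bundles.

**Lemma 2.2.** *For $d>0$, real split manifolds generate $\mathfrak N_d$, and oriented complex split manifolds generate $\Omega_d$.*

*Proof.* The product of a split manifold with a closed manifold is split.

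We use the following classical facts [St]. The unoriented and complex cobordism rings are generated by the spaces $\mathbb FP^j$ and the Milnor hypersurfaces
$$H_{ij}=\mathrm P(U_1^\perp\oplus\mathbb F^{j-i})\to\mathbb FP^i,\qquad2\le i\le j,$$
where $U_1$ is the tautological line. A generator may be replaced by any manifold of the same dimension with the same Milnor number $s$. Also, complex cobordism maps onto $\Omega_*/\text{torsion}$.

Following [BR], pull $H_{ij}$ back to the manifold of complete flags $U_1\subset\dots\subset U_{i+1}=\mathbb F^{i+1}$ with $\mathbb F^{k-1}\subset U_k$. This manifold maps to $\mathbb FP^i$ with degree one (mod 2 in the real case), and $U_1^\perp$ splits into lines over it. The number $s_{i+j-1}$ is unchanged, since $i+j-1>i$ and so only the vertical tangent bundle contributes. The resulting generators are split, except those with fibre $\mathbb FP^1$. Those are linear sphere bundles, so they bound. This handles $\mathfrak N_*$ and $\Omega_*/\text{torsion}$.

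By Wall's theorem [Wa], the torsion of $\Omega_*$ is additively generated by regular fibres of maps $N\to S^1$ representing $w_1(N)$, where $N$ is a product of manifolds of three types, each with $j\ge2$ even:

- the spaces $\mathbb CP^j$;
- orientable Dold manifolds $(S^i\times\mathbb CP^j)/((x,z)\sim(-x,\bar z))$;
- mapping tori of the maps of these Dold manifolds induced by a reflection of $S^i$.

Each such $N$ is a $\mathbb CP^j$-bundle whose structure group is generated by conjugation. The map to $S^1$ is the sum of the mapping-torus projections, so it factors through the base. Its regular fibres are therefore split. ∎

**Proposition 2.3.** *Let $\Sigma$ be connected and orientable, with nonempty boundary. Every compact connected $V_*$ with the boundary of $\Sigma\times I$ carries a plug over $(\Sigma,\varphi)$.*

*Proof.* Work in $\Omega_d$ if $V_*$ is orientable, and in $\mathfrak N_d$ otherwise.

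First let $V$ be a connected plug, and let $V'$ be connected with $[V']=[V]$. In the unoriented setting assume that $V'$ is nonorientable. We claim that $V'$ carries a plug.

Take a connected cobordism from $V$ to $V'$ relative to the boundary, with handles ordered by index and none of index $0$ or $d+1$. By (S), the level just below the $d$-handles carries a plug. That level is obtained from $V'$ by $0$-surgeries. It is therefore a connected sum of $V'$ with copies of $S^1\times S^{d-1}$, because either the cobordism is oriented or $V'$ is nonorientable. Surgeries on circles remove these summands, and (S) allows them since $d\ge3$. This proves the claim.

Now start from the trivial plug $\Sigma\times I$, and write $[V_*]$ as a signed sum of split manifolds. For each term, let $\Sigma_1$ be the unit disc bundle in the entrance level of its saddle model. Use the claim to take a connected sum with each component of the double of $\Sigma_1\times[-1,1]$, which bounds. In the unoriented setting, also add the nonorientable $S^{d-1}$-bundle over $S^1$.

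The current plug then contains $\Sigma_1\times[-1,1]$. By Lemma 2.1 we can insert the blown-up plug with the required sign. The result is connected, since $Z$ has codimension at least two. After all terms have been added, the claim applies with $V'=V_*$. ∎

## 3. The flow on $M$

Choose a hyperbolic $A\in SL(m,\mathbb Z)$ with an eigenvalue $\lambda\in(0,1)$. Block sums of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and the inverse of the companion matrix of $x^3-x-1$ provide one for every $m\ge2$. The model flow is $\partial_t$ on
$$M_0=(\mathbb T^m\times\mathbb R)/\big((x,t+1)\sim(Ax,t)\big).$$
Let $\Sigma_0$ be $\mathbb T^m$ minus a small open ball about $0$.

**First plug.** Take a very short $e\ne0$ with $Ae=\lambda e$. The curve $t\mapsto(\lambda^{-t}e,t)$ is closed, nowhere tangent to the flow, and isotopic to the periodic orbit of $0$. Its normal bundle modulo $\partial_t$ is orientable, hence trivial. Insert the surgery plug with $k=1$ in a thin flow box around this curve. The flux adjustment in Lemma 2.1 does not move the curve.

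Let $Q$ be the complement of the interior of $\Sigma_0\times[\frac13,\frac23]$ in the resulting manifold. Before the surgery, this complement was a copy of $\Sigma_0\times I$ glued to a tube $S^1\times D^m$ along $(\text{arc})\times S^{m-1}$. The surgery replaces the tube by $D^2\times S^{m-1}$. For any framing this is again attached along $(\text{arc})\times S^{m-1}$, so it is just a collar. Hence $Q\cong\Sigma_0\times I$, which embeds in $\mathbb R^d$.

**Second plug.** Embed $Q$ in a ball in $M$. By Proposition 2.3, $M\setminus\operatorname{int}Q$ carries a plug over $(\Sigma_0,dx)$. Inserting it in place of $\Sigma_0\times[\frac13,\frac23]$ produces $M$.

More generally, let $\psi$ be a volume-preserving diffeomorphism of $\mathbb T^m$ close to the identity. Insert the plug over $\psi^{-1}\Sigma_0$, so that $x$ enters it at $\psi(x)$. The manifold is still $M$. We choose $\psi$ in Section 4.

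From now on $\tau$ is the transit time of this plug, extended by $\frac13$ off $\Sigma_0$. Gronwall's inequality and transversality at the exit give $C_1$ such that, for $\ell\ge1$,
$$\tau(x)\le\ell,\quad|x-x'|\le e^{-C_1\ell}\quad\Longrightarrow\quad|\tau(x)-\tau(x')|\le e^{C_1\ell}|x-x'|.\tag{3.1}$$
The same holds for the first plug. With $\mathcal S_\ell=\{\tau>\ell\}$, we get
$$|\mathcal S_\ell|\le Ce^{-c_1\ell},\qquad\{x:\operatorname{dist}(x,\mathcal S_{2\ell})<e^{-C_1\ell}\}\subset\mathcal S_\ell.\tag{3.2}$$

**Time change.** Choose a smooth $\chi\ge0$ supported in $\mathbb T^m\times(\frac23,1)$, away from the first box, with $\int\chi(x,t)\,dt=1$ for all $x$. For a smooth $\rho$ on $\mathbb T^m$, make the time change $h=1+\chi\rho$. We require $\|\rho\|_{C^1}\le\epsilon_0$, for a small fixed $\epsilon_0\le\frac16$. Call the resulting flow $\Phi$. We choose $\rho$ in Section 5.

**Coding.** A Markov partition [B] gives a stationary mixing finite-state Markov chain $(\Omega,\mathbb P,\sigma)$ and a measure isomorphism $\pi:\Omega\to\mathbb T^m$ with $\pi\sigma=A\pi$. Write $\omega\sim_n\omega'$ if the two sequences agree on $[-n,n]$. For some $\theta>0$,
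$$\omega\sim_n\omega'\quad\Longrightarrow\quad|\pi\omega-\pi\omega'|\le Ce^{-2\theta n}.$$
By the Markov property, if $F_1,\dots,F_k\ge0$ depend on disjoint intervals of coordinates, then
$$\mathbb E\prod F_i\le\prod(C_*\mathbb EF_i).\tag{3.3}$$

The first box meets the levels $t=0$ and $t=\frac16$ over disjoint compact subsets of $\mathbb T^m$. So we can choose $t(\omega)\in\{0,\frac16\}$, depending on finitely many coordinates, such that $\iota\omega=(\pi\omega,t(\omega))$ stays away from that box.

By (P1), the map $(\omega,u)\mapsto\Phi_u\iota\omega$ identifies $\Phi$, modulo null sets, with the special flow over $\sigma$ under the roof
$$r=r_0+\rho\circ\pi.$$
Here $r_0\ge\frac13$ equals $1+t(\sigma\omega)-t(\omega)$ plus a bounded number of delays. Each delay is the excess transit time of a plug, evaluated at a locally smooth function of $\pi\omega$.

By (3.1) and Gronwall's inequality, there is $K\ge1$, independent of $\rho$, with the following property. If $\omega\sim_n\omega'$ and $n\ge Kr_0(\omega)$, then for $0\le u\le r(\omega)+1$,
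$$|r_0(\omega)-r_0(\omega')|,\quad|r(\omega)-r(\omega')|,\quad\operatorname{dist}(\Phi_u\iota\omega,\Phi_u\iota\omega')\ \le\ e^{-\theta n}.\tag{3.4}$$

Finally, put $\Gamma=\{\lambda^{-t}e:-1\le t\le2\}$. By (2.1),
$$r_0\le C(1+D_1+D_2)\circ\pi,\qquad D_1=\log^+\frac1{\operatorname{dist}(\cdot,\Gamma)},\qquad D_2=\tau\circ\psi.\tag{3.5}$$

## 4. Long delays do not cluster

Call $u:\Omega\to[0,\infty]$ **tame** if there is $\kappa>0$ with the following property. For every $\epsilon>0$ there are $\ell,C$ such that
$$\mathbb E\exp\Big(\kappa\sum_{j=0}^{n-1}(u1_{u>\ell})\circ\sigma^j\Big)\le Ce^{\epsilon n}\qquad\text{for all }n.$$

**Proposition 4.1.** *For a suitable $\psi$, the function $r_0$ is tame.*

By (3.5), $r_01_{r_0>\ell}\le C\sum_i(D_i1_{D_i>\ell/C})\circ\pi$ for large $\ell$. By Cauchy–Schwarz, it suffices to show that $D_1\circ\pi$ and $D_2\circ\pi$ are tame.

### 4.1. The first plug

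For a small $c>0$, the inequality $D_1(x)\ge k$ implies
$$|A^px|\le C\lambda^p+\|A\|^pe^{-k}\le C\lambda^p\qquad(0\le p\le4ck).$$
Since $0\notin\Gamma$, there are $p_0,\ell_0$ such that then $D_1(A^px)<\ell_0$ for $p_0\le p\le4ck$.

Taking $p=\lfloor ck\rfloor$, we also see that $\{D_1\circ\pi\ge k\}$ lies in an event of probability at most $Ce^{-c'k}$ that depends only on the coordinates in $[p,3p]$. This event is the union of the cylinders on $[p,3p]$ that meet $\{|A^{2p}\pi\omega|\le C\lambda^{2p}\}$.

By Hölder's inequality we may restrict $j$ to one residue class modulo $p_0$. For an integer $\ell\ge\ell_0$, bound the exponential by
$$\prod_j\Big(1+\sum_{k\ge\ell}e^{\kappa(k+1)}1\{k\le D_1(A^j\pi\omega)<k+1\}\Big)$$
and expand. In each nonzero term the intervals $[j,j+4ck]$ are disjoint. By (3.3), the expectation is at most $(1+C\sum_{k\ge\ell}e^{(\kappa-c')k})^n$. Taking $\kappa<c'$ proves tameness.

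### 4.2. Alternating shears

Fix an integer $N_0\ge2$ with $c_1N_0\ge mC_1+2$. Put $N_*=(m-1)\binom{N_0}2+2$ and $k_j=(1,j,\dots,j^{m-1})$. Define
$$\psi_a=S_{N_*}\circ\dots\circ S_1,\qquad S_j(x)=x+p_j(k_j\cdot x),$$
where $p_j:\mathbb R/\mathbb Z\to k_j^\perp$ is a trigonometric polynomial of degree at most $N_0$. These maps preserve volume. The coefficient vector $a$ ranges over a small dyadic cube $\mathcal Q$ containing $0$. We show that almost every $a$ works.

**Lemma 4.2.** *There is $h_0>0$ such that, if $n\le N_0$ points $x_i$ have mutual distances in $[h,h_0]$, then for every measurable $\mathcal S\subset\mathbb T^m$,*
$$\big|\{a\in\mathcal Q:\psi_a(x_i)\in\mathcal S\text{ for all }i\}\big|\le Ch^{-C}|\mathcal S|^n.$$
*For $n=1$ the bound is $C|\mathcal S|$.*

*Proof.* Any $m$ of the $k_j$ are independent. So every vector $w$ satisfies $|k_j\cdot w|\ge c|w|$ for all but at most $m-1$ indices $j$. Partial compositions of the shears are $C^1$-close to the identity. Hence there are two stages $j$ at which the values of $k_j\cdot x$ on the current images of the points are $ch$-separated in $\mathbb R/\mathbb Z$.

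At either stage, Lagrange interpolation gives a variation of $p_j$, of size at most $Ch^{-2N_0}$, that moves one chosen point by any unit vector in $k_j^\perp$ and fixes the others. The two hyperplanes span $\mathbb R^m$, uniformly so after applying matrices close to the identity.

Thus the differential of $a\mapsto(\psi_a(x_i))_i$ has a right inverse of norm at most $Ch^{-2N_0}$. Second derivatives are bounded. So on each ball of radius $ch^{2N_0}$, the map can be completed by linear coordinates to a diffeomorphism with Jacobian at least $ch^C$. Summing over a cover by such balls gives the bound. For $n=1$, take $h=h_0$. ∎

**Lemma 4.3.** *There are $C_2,N_1$ such that, for almost every $a$ and all large $k$, no orbit segment $x,Ax,\dots,A^kx$ has more than $N_1$ times at which $D_2>C_2k$.*

*Proof.* There are at most $e^{Ck}$ points of period at most $k$. By Lemma 4.2 and Borel–Cantelli, there is $C_3$ such that, for almost every $a$ and large $k$, they all satisfy $D_2\le C_3k$.

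Since $\sup_{p\ge1}\|(A^p-\mathrm{Id})^{-1}\|<\infty$, every $x$ lies within $C|A^px-x|$ of a fixed point of $A^p$. So (3.2) gives $C_4$ such that
$$D_2(x)>2C_3k\quad\Longrightarrow\quad|A^px-x|\ge h:=e^{-C_4k}\quad(1\le p\le k).$$

Let $C_2\ge2C_3$ and $\ell=C_2k/2$. Let $N_1$ be $N_0$ times the size of a cover of $\mathbb T^m$ by sets of diameter $h_0/2$. A segment violating the lemma contains $N_0$ points of $\psi_a^{-1}\mathcal S_{2\ell}$ with mutual distances in $[h,h_0/2]$.

Replace its initial point by the nearest point of a fixed $e^{-C_1\ell-Ck}$-net. The corresponding iterates lie in $\psi_a^{-1}\mathcal S_\ell$, with mutual distances in $[h/2,h_0]$. By Lemma 4.2, the parameters for which this happens for some net point and some set of times have measure at most
$$Ce^{mC_1\ell+Ck}(k+1)^{N_0}h^{-C}e^{-c_1N_0\ell}\le e^{C'k-2\ell}.$$
Here $C'$ does not depend on $C_2$. Take $C_2>C'$ and apply Borel–Cantelli. ∎

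### 4.3. The second plug

We work scale by scale. The point is that shorter delays depend only on coarse digits of $a$, which leaves the finer digits free to make longer delays rare.

Fix $\beta>0$ with $C_1\beta<\min(\log2,\,2\theta/5)$, and put $\kappa_1=c_1\beta/3$. Fix an odd integer $R>\max(1,\dim\mathcal Q/\kappa_1)$, and put $n_i=R^i$. The *level-$i$ cube* of $a$ is its dyadic cube of side $2^{-n_i}$.

Let $\mathcal E_i(a)$ be the set of $\omega$ such that $\tau(\psi_{a'}\pi\omega')>2\beta n_i$ for some $\omega'\sim_{n_i/5}\omega$ and some $a'$ in that cube. By (3.2), for large $i$,
$$\{D_2\circ\pi>2\beta n_i\}\subset\mathcal E_i(a)\subset\{D_2\circ\pi>\beta n_i\}.\tag{4.1}$$

The *level-$i$ intervals* are $J=[kn_i,(k+1)n_i)$, $k\in\mathbb Z$. Call $j$ *central* in $J$ if $[j-n_i/5,j+n_i/5]\subset J$. Let $\chi_J$ be the indicator that $\sigma^j\omega\in\mathcal E_i(a)$ for some central $j$. It depends only on $\omega|_J$ and the level-$i$ cube of $a$.

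For $i_0\le i$, set
$$w_J=\exp\Big(\kappa_1\sum_{J'}|J'|\chi_{J'}\Big)=w_J^-\,e^{\kappa_1n_i\chi_J},\qquad\zeta_i=\mathbb Ew_J,$$
where the sum runs over the intervals $J'\subset J$ of levels $i_0,\dots,i$. By stationarity, $\zeta_i$ does not depend on $J$.

Fix $J$. As $a$ and $i_0$ vary, $w_J^-$ ranges over at most $(i+1)e^{\kappa_1n_i}$ functions of $\omega$, since it depends on $a$ only through its level-$(i-1)$ cube. For each such function $w$, Lemma 4.2 and (4.1) give
$$\int_{\mathcal Q}\mathbb E[w\chi_J]\,da\le Cn_ie^{-3\kappa_1n_i}\,\mathbb Ew.$$
Apply Markov's inequality, a union bound over $w$, and Borel–Cantelli. For almost every $a$, all large $i_0$ and all $i\ge i_0$, we obtain
$$\mathbb E[w_J^-\chi_J]\le e^{-\kappa_1n_i}\,\mathbb Ew_J^-.$$
Hence $\zeta_{i_0}\le2$. By (3.3), $\zeta_i\le2\,\mathbb Ew_J^-\le2(C_*\zeta_{i-1})^R$ for $i>i_0$. Summing the resulting inequalities for $n_i^{-1}\log\zeta_i$ gives
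$$\zeta_i\le\exp(Cn_i/n_{i_0}).\tag{4.2}$$

Shifting the level-$i$ intervals by $(n_i-1)/2$ gives a second nested grid, for which (4.2) also holds. At each large level, every integer is central in one of the two grids.

Given $n$, take the least $i\ge i_0$ with $n_i\ge n$. By Lemma 4.3, an interval of length $n_{i'}$, $i'\ge i_0$, contains a bounded number of times with $D_2>2\beta n_{i'}$. For $i_0\le i'\le i$, charge each time with $2\beta n_{i'}<D_2\le2\beta n_{i'+1}$ to a level-$i'$ interval in which it is central. This gives
$$\sum_{j<n}(D_21_{D_2>2\beta n_{i_0}})(A^j\pi\omega)\le C\sum_J\log w_J+C\max_{j<n}D_2(A^j\pi\omega).$$
Here $J$ runs over the at most four level-$i$ intervals of the two grids that meet $[0,n)$, and $C$ does not depend on $i_0$.

By Hölder's inequality, (3.2) and (4.2), there is $\kappa>0$, independent of $i_0$, for which the exponential moment of the left side is at most $Cn\exp(Cn/n_{i_0})$. Since $i_0$ can be arbitrarily large, $D_2\circ\pi$ is tame. This proves Proposition 4.1. ∎

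## 5. Exponential mixing

Fix $\psi$ as in Proposition 4.1, and let $\kappa$ be a tameness constant for $r_0$. Let $\mu$ now denote the normalized invariant volume of $\Phi$.

For $\|f\|_{C^1},\|g\|_{C^1}\le1$, put $\mathcal C_{f,g}(t)=\int f\cdot g\circ\Phi_t\,d\mu$. Splitting orbits at their returns shows that, for $\operatorname{Re}s>0$, its Laplace transform is
$$\widehat{\mathcal C}_{f,g}(s)=\frac1{\mathbb Er}\sum_{n\ge0}\mathcal I_n(s),\qquad\mathcal I_n=\mathbb E\prod_{j=0}^nF_j\circ\sigma^j\quad(n\ge1).$$
Here $F_j=e^{-sr}$ for $0<j<n$, and the end factors are
$$F_0=\int_0^re^{-s(r-u)}f(\Phi_u\iota\omega)\,du,\qquad F_n=\int_0^re^{-su}g(\Phi_u\iota\omega)\,du.$$
The term $\mathcal I_0$ counts pairs of times with no return between them. It is bounded and holomorphic in a strip about the imaginary axis, because $\mathbb Ee^{\kappa r_0}<\infty$.

### 5.1. An expansion in local terms

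Choose a representative $\omega^{(q)}$ of each $\sim_q$ class, and define
$$F^{(q)}(\omega)=F(\omega^{(q)})\,1\{Kr_0(\omega^{(q)})\le q\}.$$
Given an integer $L$, put
$$\Delta_{j,L}=F_j^{(L)}\circ\sigma^j,\qquad\Delta_{j,q}=(F_j^{(q)}-F_j^{(q-1)})\circ\sigma^j\quad(q>L).$$
Thus $\Delta_{j,q}$ depends only on the coordinates in $[j-q,j+q]$.

Let $M_{j,L}=\max(1,|\Delta_{j,L}|)$, and $M_{j,q}=|\Delta_{j,q}|$ for $q>L$. For $\mathbf q=(q_0,\dots,q_n)$ with all $q_j\ge L$, put $|\mathbf q|=\sum_{q_j>L}q_j$. Set $\eta=\min(1,\theta/2,\kappa/(4K))$.

**Lemma 5.1.** *For every $\delta>0$ there are $\epsilon,L_0,C$ such that, if $L\ge L_0$, $|\operatorname{Re}s|\le\epsilon$ and $|s|\le e^{\theta L/3}$, then*
$$\mathcal I_n=\sum_{\mathbf q}\mathbb E\prod_j\Delta_{j,q_j},\qquad\sum_{\mathbf q}e^{\eta|\mathbf q|}\,\mathbb E\prod_jM_{j,q_j}\le Ce^{\delta n}.$$
*In particular, $|\mathcal I_n(s)|\le Ce^{\delta n}$ throughout $|\operatorname{Re}s|\le\epsilon$.*

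*Proof.* After dividing the two end factors by a constant depending on $\epsilon$, every factor satisfies $|F|\le e^{2\epsilon r_0}$. By (3.4), $|F^{(q)}|\le e^{2\epsilon(r_0+1)}$. Also by (3.4), if $q\ge K(r_0+1)$, the cutoff equals one and
$$|F^{(q)}-F|\le C(1+|s|)e^{2\epsilon r_0}e^{-\theta q}.$$
Consequently, with $r_0$ evaluated at $\sigma^j\omega$,
$$M_{j,L}+\sum_{q>L}e^{\eta q}M_{j,q}\le e^{2\epsilon(r_0+1)}\Big(1+Ce^{-\theta L/6}+Ce^{\kappa r_0/4}1_{K(r_0+2)>L}\Big).$$
Choose a large $\ell$ for which the tameness bound holds with exponent $\delta/2$. Then choose $\epsilon\le\kappa/8$ with $2\epsilon(\ell+2)\le\delta/2$. For large $L$, the right side is at most $\exp(\delta/2+\kappa r_01_{r_0>\ell})$. Multiply over $j$ and take expectations. ∎

### 5.2. Choice of the time change

Take independent standard Gaussians $g_k,g_k'$, and put
$$\rho(x)=\sum_{k\in\mathbb Z^m}e^{-\log^2(2+|k|)}\big(g_k\cos2\pi k\cdot x+g_k'\sin2\pi k\cdot x\big).$$
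This function is almost surely smooth, and $\|\rho\|_{C^1}\le\epsilon_0$ with positive probability. For an integer $\Lambda$ and $N=\Lambda L$, define
$$G_{L,\xi}=\mathbb E\Big[\prod_{j=1-L}^{N+L}(e^{-i\xi r})^{(L)}\circ\sigma^j\ \Big|\ \omega_k,\ k\notin[1,N]\Big].$$
It depends on only $4L$ of the conditioning symbols.

**Lemma 5.2.** *There is $\Lambda$ such that, for almost every $\rho$ and all large $L$, we have $|G_{L,\xi}|\le e^{-L}$ for all conditioning symbols and all $e^{\theta(L-1)/3}\le|\xi|\le e^{\theta L/3}$.*

*Proof.* Fix $\xi$ and the conditioning symbols, and take two conditionally independent samples $\omega,\omega'$. Put $x_j=\pi((\sigma^j\omega)^{(L)})$, define $x_j'$ likewise, and let $\mathfrak m=\sum_j(\delta_{x_j}-\delta_{x_j'})$. The cutoffs do not involve $\rho$, so Gaussian integration gives
$$\mathbb E_\rho|G_{L,\xi}|^2\le\mathbb E_{\omega,\omega'}\,e^{-\xi^2V/2},\qquad V=\sum_ke^{-2\log^2(2+|k|)}|\widehat{\mathfrak m}(k)|^2.$$

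Suppose first that some $x_j$ is at distance at least $1/N$ from all the $x_k'$. The function $(1-N|x-x_j|)_+$ then has $\mathfrak m$-integral at least $1$, and $\|\mathfrak m\|\le6N$. Approximate this function uniformly within $1/(12N)$ by a Fejér mean of degree $N^C$. It follows that $|\widehat{\mathfrak m}(k)|\ge N^{-C'}$ for some $|k|\le N^{C'}$. Hence $V\ge e^{-C\log^2N}$, and $\xi^2V\ge e^{\theta L/2}$ for large $L$.

Otherwise, fix $\omega'$ and put $p=\lceil\theta^{-1}\log N\rceil$, which is at most $L$ for large $L$. For every $j$, the image under $\pi$ of the $\sim_p$ class of $\sigma^j\omega$ lies in the $2/N$-neighbourhood of $\{x_k'\}$. That neighbourhood has volume at most $C/N$, since $m\ge2$.

There are at least $N/(3p)$ disjoint windows $[j-p,j+p]$ in $[1,N]$. Because the chain is mixing, the conditioning changes probabilities on $[1,N]$ by at most a bounded factor. By (3.3), this second case has probability at most
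$$C(C/N)^{N/(3p)}\le e^{-\theta N/4}.$$

Thus $\mathbb E_\rho|G_{L,\xi}|^2\le2e^{-\theta\Lambda L/4}$ for large $L$. There are at most $e^{CL}$ choices of the conditioning symbols and of $\xi$ in an $e^{-2L}$-net, with $C$ independent of $\Lambda$. For large $\Lambda$, Markov's inequality and Borel–Cantelli give $|G_{L,\xi}|\le e^{-L}/2$ for all these choices, once $L$ is large. The bound $|\partial_\xi G_{L,\xi}|\le3N(L+\|\rho\|_\infty)$ handles the remaining $\xi$. ∎

Fix such a $\rho$ with $\|\rho\|_{C^1}\le\epsilon_0$. The flow is now determined. Use Lemma 5.1 with $\delta=\eta/(6(\Lambda+4))$.

### 5.3. High frequencies

Let $s=i\xi$ with $|\xi|$ large, and choose $L$ as in Lemma 5.2. Place $b=\lfloor(n+1)/(N+4L)\rfloor$ consecutive intervals of length $N+4L$ in $\{0,\dots,n\}$. Call the middle $N$ sites of each its *core*.

Given $\mathbf q$, call a core *clean* if it meets no interval $[j-q_j,j+q_j]$ with $q_j>L$. Each such interval meets at most $3q_j/L$ cores. So the number $b'$ of clean cores is at least $b-3|\mathbf q|/L$.

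Condition on all coordinates outside the clean cores. The clean cores become independent, and the factors that involve any one of them integrate to a translate of $G_{L,\xi}$. Hence
$$\Big|\mathbb E\prod_j\Delta_{j,q_j}\Big|\le e^{-Lb'}\,\mathbb E\prod_jM_{j,q_j}.$$
Since $e^{-Lb'}\le e^{-\eta Lb'/3}\le e^{-\eta Lb/3+\eta|\mathbf q|}$, Lemma 5.1 gives
$$|\mathcal I_n(i\xi)|\le Ce^{-\eta Lb/3+\delta n}\le C|\xi|e^{-\delta n}.$$

We also know that $|\mathcal I_n(s)|\le Ce^{\delta n}$ in a strip. Apply the two-constants theorem on half-discs of fixed radius whose diameters lie on the imaginary axis. It gives $\epsilon',\xi_0>0$ such that
$$|\mathcal I_n(s)|\le C|s|e^{-\delta n/2}\qquad\big(|\operatorname{Re}s|\le\epsilon',\ |\operatorname{Im}s|\ge\xi_0\big).\tag{5.1}$$
So $\widehat{\mathcal C}_{f,g}$ extends holomorphically to this region, where it is $O(|s|)$.

### 5.4. Bounded frequencies

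Fix $L$ so large that Lemma 5.1 applies on
$$\mathcal R=\{|\operatorname{Re}s|<\epsilon',\ |\operatorname{Im}s|<\xi_0+1\}.$$
Call $k\in\{1,\dots,n\}$ a *cut* of $\mathbf q$ if
$$j+q_j<k+L\ \text{ for all }j<k,\qquad j-q_j\ge k-L\ \text{ for all }j\ge k.$$
The cuts divide $\mathbf q$ uniquely into strings with no internal cuts. A site with $q_j=L$ obstructs no cut, and any other site obstructs at most $2q_j$ cuts. So a string of length $p$ has $|\mathbf q|\ge(p-1)/2$.

The words $\mathbf w_k=\omega|_{[k-L,k+L)}$ form a finite-state Markov chain. The factors of a string between cuts $k<k'$ depend only on $\mathbf w_k,\dots,\mathbf w_{k'}$. The first and last strings depend only on the past and on the future of their cuts, respectively. Conversely, strings satisfying the cut inequalities at their ends can be concatenated freely.

The Markov property therefore gives, for small $|z|$,
$$\sum_{n\ge1}z^{n+1}\mathcal I_n(s)=u_0+u\,(\mathrm{Id}-B)^{-1}v.$$
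The scalar $u_0$ sums the configurations without cuts. The vectors $u$ and $v$ sum the first and last strings. The matrix $B$ sums the middle strings:
$$B_{\mathbf w\mathbf w'}=\sum_{p\ge1}z^p\sum_{\text{strings of length }p}\mathbb E\Big[1_{\mathbf w_{p+1}=\mathbf w'}\prod_{j=1}^{p}\Delta_{j,q_j}\ \Big|\ \mathbf w_1=\mathbf w\Big].$$

By Lemma 5.1, strings of length $p$ contribute at most $C|z|^pe^{(\delta-\eta/2)p}$ to any of these series. So all four are bounded and holomorphic on $\{|z|<e^{\eta/4}\}\times\mathcal R$.

The determinant $\mathcal D=\det(\mathrm{Id}-B)$ does not depend on $f,g$, and it equals $1$ at $z=0$. By Cramer's rule,
$$\mathcal D\sum_{n\ge1}z^{n+1}\mathcal I_n=\mathcal N$$
with $\mathcal N$ bounded and holomorphic. For $\operatorname{Re}s>0$ the series converges beyond $|z|=1$, because $r\ge\frac16$.

Let $k$ be least such that $\partial_z^k\mathcal D(1,\cdot)\not\equiv0$. Differentiating $k$ times at $z=1$ gives
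$$\sum_{n\ge1}\mathcal I_n(s)=\frac{\partial_z^k\mathcal N(1,s)}{\partial_z^k\mathcal D(1,s)}.\tag{5.2}$$
Thus $\widehat{\mathcal C}_{f,g}$ is meromorphic on $\mathcal R$, with poles in a discrete set that does not depend on $f,g$.

### 5.5. Proof of Theorem A

By the spectral theorem,
$$\lim_{x\downarrow0}x\,\widehat{\mathcal C}_{f,g}(x+i\xi)=\int f\,\Pi_\xi g\,d\mu,$$
where $\Pi_\xi$ projects onto the eigenfunctions of frequency $\xi$. By (5.1), $\Pi_\xi=0$ for $|\xi|\ge\xi_0$.

The flow is ergodic because $A$ is, so its eigenfrequencies form a subgroup of $\mathbb R$. This subgroup is bounded, hence trivial. So if $\int g\,d\mu=0$, then $\widehat{\mathcal C}_{f,g}$ has no poles on the imaginary axis.

Narrow the strip to exclude the zeros of the denominator in (5.2) that lie off the axis. Then (5.1), (5.2) and the maximum principle give $\gamma_0\in(0,1)$ such that $\widehat{\mathcal C}_{f,g}$ is holomorphic on $|\operatorname{Re}s|\le\gamma_0$, with
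$$|\widehat{\mathcal C}_{f,g}(s)|\le C(1+|s|)\|f\|_{C^1}\|g\|_{C^1}.$$

Put $\tilde g=(1+X)^3g$, which also has mean zero. Then $(1+\partial_t)^3\mathcal C_{f,g}=\mathcal C_{f,\tilde g}$. So $\mathcal C_{f,g}$ is $e^{-t}$ times a quadratic polynomial determined by its initial derivatives, plus the inverse Laplace transform of $(1+s)^{-3}\widehat{\mathcal C}_{f,\tilde g}$. Moving the contour to $\operatorname{Re}s=-\gamma_0$ gives
$$|\mathcal C_{f,g}(t)|\le Ce^{-\gamma_0t}\|f\|_{C^1}\|g\|_{C^4}\qquad(t\ge0).$$

For $f,g$ of unit norm in $H^\alpha$, where we may assume $\alpha\le1$, smooth them at scale $h$. This changes the correlation by $O(h^\alpha)$, and the smoothed functions have $C^4$ norms $O(h^{-4-d/2})$. Taking $h=e^{-ct}$ with $c$ small gives exponential decay. Negative times follow by exchanging $f$ and $g$.

Finally, Moser's theorem [Mo] gives a diffeomorphism of $M$ carrying our invariant probability density to the prescribed one. Conjugating by it completes the proof. ∎

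## 6. Proof of Corollary B

We follow the method of [CDE, FI]. Write $\mathcal L=\Delta-\nabla U\cdot\nabla$, and take norms in $L^2(\mu)$. Let $\gamma$ be the rate in Theorem A for $\alpha=1$, and put $T=2+\gamma^{-1}|\log\nu|$. Suppose $\|h(0)\|=1$, and set
$$\epsilon=1-\|h(T)\|^2=2\nu\int_0^T\|\nabla h\|^2\,dt.$$
Choose $t_0\in[0,1]$ and $t_1\in[T-1,T]$ with $\nu\|\nabla h(t_i)\|^2\le\epsilon$.

The energy inequality $\frac d{dt}\|\nabla h\|^2+2\nu\|\mathcal Lh\|^2\le C\|\nabla h\|^2$ gives $\nu^2\int_{t_0}^T\|\mathcal Lh\|^2\,dt\le C\epsilon$. By Duhamel's formula,
$$\|h(t_1)-h(t_0)\circ\Phi_{t_0-t_1}\|\le C\sqrt{T\epsilon}.$$
Pairing with $h(t_1)$, and using Theorem A and the Poincaré inequality, we get
$$1-\epsilon\le C\sqrt{T\epsilon}+Ce^{-\gamma(T-2)}\epsilon/\nu=C\sqrt{T\epsilon}+C\epsilon.$$
Hence $\epsilon\ge c/T$. Iterating over intervals of length $T$ gives the rate $c/T^2$. ∎
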